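\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{qu}{Question}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\def\le{\leqslant}
\def\ge{\geqslant}
\def\eps{\varepsilon}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\HH{\mathcal{H}}
\def\SS{\mathcal{S}}
\def\YY{\mathcal{Y}}
\def\MM{\mathcal{M}}
\def\CC{\mathcal{C}}
\def\Var{\operatorname{Var}}
\def\Cov{\operatorname{Cov}}
\def\dist{\operatorname{dist}}

\title{Noise sensitivity without noise in continuum percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that crossings in the Poisson Boolean model are sensitive to perturbations which contain no randomness. In every dimension, if the balls are replaced by any other symmetric convex body, or if the points are moved by a linear map which is not an isometry, then the new crossing event is asymptotically independent of the old one. More generally, a local observation of the Poisson process either determines every crossing or asymptotically reveals nothing about it. We also show that at the critical intensity there is, almost surely, a dense set of volume-preserving linear maps under which the process percolates. Our main tool is an inequality of Aizenman--Grimmett type for two copies of the model. It shows that any local loss of information is as destructive as independent noise.
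\end{abstract}

\maketitle

\section{Introduction}

Benjamini, Kalai and Schramm~\cite{BKS} discovered that critical planar percolation is \emph{noise sensitive}: after a small random proportion of the edges is resampled, the crossing of a large square is almost independent of what it was before. Quantitative forms of this fact~\cite{SS,GPS,TV} imply that dynamical percolation has exceptional times with an infinite cluster. Ahlberg, Broman, Griffiths and Morris~\cite{ABGM} brought the subject to the continuum by proving noise sensitivity for the Gilbert disc model. Their work has since been extended to Voronoi percolation~\cite{AGMT,AB,Van} and to other Boolean models~\cite{LPY,BPY}.

In all of these results the perturbation supplies fresh randomness, and the proofs depend on it. In the continuum there are equally natural perturbations which supply none. We may shear the configuration slightly, or keep the points fixed and turn the discs into ellipses. The perturbed model is then a deterministic function of the original one. We shall show that it nevertheless forgets the original crossings, in every dimension, and that such perturbations create infinite clusters at criticality.

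Let $d\ge2$ and let $\eta$ be a Poisson process of intensity $\lambda>0$ in $\RR^d$. Given a symmetric convex body $K$, the \emph{$K$-graph} joins $x,y\in\eta$ when $x-y\in K$. The \emph{Gilbert graph} is the case in which $K$ is the closed unit ball; it records the overlaps in the Boolean model with radius $1/2$. Let $\theta(\lambda)$ be the probability that a point added at the origin lies in an infinite component of the Gilbert graph, and let $\lambda_c$ be the critical intensity. See~\cite{MR} for background.

For a box $D=\prod_i[a_i,b_i]$ with $b_1-a_1>2$, set
\[
A_1=\{x\in D:x_1\le a_1+1\},\qquad A_2=\{x\in D:x_1\ge b_1-1\},\qquad D^\circ=D\setminus(A_1\cup A_2).
\]
Let $f^K_D(\eta)=1$ if the $K$-graph on $\eta\cap D$ contains a path from $A_1$ to $A_2$, and let $f^K_D(\eta)=0$ otherwise. For the Gilbert graph we write $f_D$.

\begin{defn}
A sequence of boxes $(D_n)$ is \emph{admissible} if its shortest side tends to infinity, and either the boxes are cubes or $\theta(\lambda)=0$.
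\end{defn}

Thus growing cubes are admissible at every intensity, including $\lambda_c$. Other boxes are of interest because their lengths can be tuned so that $\E[f_{D_n}]=1/2$.

\begin{thm}\label{thm:chaos}
Let $d\ge2$ and $\lambda>0$, and let $(D_n)$ be admissible.
\begin{itemize}
\item[$(i)$] If $K$ is any symmetric convex body other than the unit ball, then
\[
\Cov\big(f_{D_n}(\eta),f^K_{D_n}(\eta)\big)\to0.
\]
\item[$(ii)$] If $T$ is any invertible linear map which is not orthogonal, then
\[
\Cov\big(f_{D_n}(\eta),f_{D_n}(T\eta)\big)\to0.
\]
\end{itemize}
\end{thm}

For example, let $d=2$ and $\lambda=\lambda_c$, and let $T(x,y)=(x+10^{-100}y,y)$. Then $\eta$ and $T\eta$ have the same law, and each crosses a large square with probability bounded away from $0$ and $1$~\cite{Alex}. The two crossings are asymptotically independent.

Behind Theorem~\ref{thm:chaos} lies a dichotomy. Tile $\RR^d$ by the \emph{cells} $Q_z=Lz+[-L/2,L/2)^d$, where $z\in\ZZ^d$. Let $X_z=((\eta\cap Q_z)-Lz,\,u_z)$, where the $u_z$ are independent uniform variables, which are available as a source of extra randomness. A \emph{local observation} is a family $Y_z=\Psi(X_z)$, where $\Psi$ is an arbitrary measurable map. Let $\YY_D$ be the $\sigma$-field generated by $Y_z$ for the cells contained in $D^\circ$, and by $X_z$ for all other cells.

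\begin{thm}[All or nothing]\label{thm:all}
For every $d\ge2$, every $\lambda>0$ and every local observation, one of the following holds.
\begin{itemize}
\item[$(a)$] For every box $D$, the crossing $f_D$ is almost surely determined by $\YY_D$.
\item[$(b)$] $\Var\big(\E[f_{D_n}\,|\,\YY_{D_n}]\big)\to0$ for every admissible sequence $(D_n)$.
\end{itemize}
\end{thm}

To rule out $(a)$ it is enough to exhibit one chain of points containing a link which the observation cannot resolve. So knowing the coordinates of all the points to a hundred decimal places gives no information about a large crossing. The familiar random perturbations are also covered: $Y_z$ may be a thinning of $\eta\cap Q_z$, or the positions of these points after they have performed Brownian motions.

Our third result is a deterministic counterpart of the existence of exceptional times. Let $\MM$ be the manifold of positive definite symmetric $d\times d$ matrices with determinant $1$. It has dimension $m=d(d+1)/2-1$. For $g\in\MM$, let $G_g$ be the graph on $\eta$ which joins $x$ and $y$ when $|x-y|_g\le1$, where $|x|_g^2=\langle x,gx\rangle$. This is the Gilbert graph of $g^{1/2}\eta$, which has the same law as $\eta$. Define
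\[
\mathcal E=\{g\in\MM: G_g\text{ has an infinite component}\}.
\]
If $\lambda<\lambda_c$ then $\mathcal E$ is almost surely empty, since nearby ellipsoids all fit into a slightly larger one.

\begin{thm}\label{thm:exc}
Let $d\ge2$ and $\lambda=\lambda_c$. Almost surely, $\mathcal E$ is dense in $\MM$. Moreover, its intersection with every non-empty open set has positive Hausdorff dimension, and has dimension at least $m-2$.
\end{thm}

For a fixed $g$ there is no infinite component at $\lambda_c$ when $d=2$~\cite{Alex} or when $d$ is large~\cite{HHLM}. The same is expected in every dimension, and has recently been proved for bond percolation on lattices~\cite{OAI}. Our proofs do not rely on this.

The closest earlier results concern \emph{selective} noise. Garban, Pete and Schramm~\cite{GPS} showed that resampling only the vertical edges of $\ZZ^2$ decorrelates crossings, using fine planar estimates on the Fourier spectrum. Crossing probabilities conditioned on part of the planar randomness are studied in~\cite{ABGM,Ahl,AGMT}, and noise arising from exclusion processes in~\cite{BGS,GV}. Theorem~\ref{thm:exc} is in the spirit of the exceptional planes of Benjamini and Schramm~\cite{BS}. There, however, different planes meet different points of the process, whereas here every $g$ uses the same points.

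In Section~\ref{sec:over} we state our main tool and outline its proof, which occupies Sections~\ref{sec:wire} and~\ref{sec:comp}. Section~\ref{sec:alg} contains the estimates for ordinary noise that we need. We prove Theorems~\ref{thm:chaos} and~\ref{thm:all} in Section~\ref{sec:main} and Theorem~\ref{thm:exc} in Section~\ref{sec:exc}. Section~\ref{sec:open} lists some problems that we have not solved.

\section{Further results, and an overview of the proof}\label{sec:over}

We write $|\cdot|$ for the Euclidean norm and $B(x,r)$ for its open balls. A norm $\|\cdot\|$ is \emph{$\delta$-close} if $\big|\|x\|-|x|\big|\le\delta|x|/10$ for all $x$. In Sections~\ref{sec:over}--\ref{sec:comp}, graphs and crossings are defined using such a norm. We also use $\|\cdot\|_2$ for the $L^2$-norm of a random variable.

\subsection{Switches}

A switch is a piece of the configuration which behaves like a single edge, and whose state is partly hidden. Fix $r\ge3$ and $L>2r$. A configuration $\gamma$ in $B(0,r)$ is \emph{wired} if it has exactly two points $t_1,t_2$ outside $B(0,r-1.1)$, and these lie within distance $0.1$ of $(r-\frac12)e_1$ and $-(r-\frac12)e_1$ respectively. Let $\beta(\gamma)=1$ if $t_1$ and $t_2$ are connected in $\gamma$, and let $\beta(\gamma)=0$ otherwise. No point of $\gamma$ other than $t_1$ and $t_2$ can have a neighbour outside $B(0,r)$.

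\begin{defn}[Switch]
A \emph{switch} consists of a $\sigma$-field $\HH\subset\sigma(\eta\cap B(0,r),u_0)$ and an event $\Gamma\in\HH$, such that on $\Gamma$ the configuration $\eta\cap B(0,r)$ is wired and $t_1,t_2$ are $\HH$-measurable. Its \emph{strength} is
\[
\kappa=\E\big[\mathbf 1_\Gamma\Var(\beta\,|\,\HH)\big].
\]
\end{defn}

Given $Z\subset\ZZ^d$, place a copy of the switch in each cell $Q_z$ with $z\in Z$. Let $\SS_Z$ be the $\sigma$-field generated by these copies of $\HH$, by the points of $\eta$ outside the corresponding balls, and by the $u_z$ with $z\notin Z$. We call $Z$ \emph{$\ell$-dense} in a set if every ball of radius $\ell$ in that set contains a cell $Q_z$ with $z\in Z$. Let $\eta^{[s]}$ be obtained from $\eta$ by resampling each cell independently with probability $s$.

\begin{thm}[Comparison theorem]\label{thm:comp}
Given $d,\lambda,r,L$ and $\ell$, there exist $c,\delta>0$ such that the following holds for every $\delta$-close norm and every switch of strength $\kappa>0$. If all sides of the box $D$ are longer than $1/c$, and $Z$ is $\ell$-dense in $D^\circ$, then
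\[
\Var\big(\E[f_D\,|\,\SS_Z]\big)\le\Cov\big(f_D(\eta),f_D(\eta^{[c\kappa]})\big).
\]
\end{thm}

The theorem requires neither criticality nor any estimate on crossing probabilities.

\subsection{The method}

Suppose that each cell is hidden entirely with probability $s$, has its switch hidden with probability $t$, and is otherwise revealed. Let $\Phi(s,t)$ be the second moment of the conditional probability of a crossing. As in~\cite{AGMT,TV}, its derivatives are governed by sums of \emph{squares} of conditional pivotal probabilities. We shall show that $-\partial_s\Phi\le-(C/\kappa)\,\partial_t\Phi$, and then integrate, following Aizenman and Grimmett~\cite{AG}.

Their method turns a pivotal cell into a pivotal switch by a local modification; see~\cite{FPR} for a continuum version. Here the squares correspond to two copies of the model, which may need different modifications. The point is that only boundedly many modifications are relevant, so the Cauchy--Schwarz inequality allows us to use the same one in both copies. What remains is to bound the effect of ordinary noise, and for this we use the algorithms of Schramm and Steif~\cite{SS}.

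Throughout, $c$ and $C$ denote positive constants which may depend on $d,\lambda,r,L$ and $\ell$, but not on the switch, the norm or the box. We use the Mecke formula and the Harris inequality without comment.

\section{A wiring lemma}\label{sec:wire}

In this section we show that two non-adjacent paths can always be led to the two ends of a switch, with room to spare. Let $\rho$ be large in terms of $d,r,L$ and $\ell$, and set
\[
R=2\sqrt d\,\rho,\qquad \alpha=\frac1{20\sqrt d},\qquad q=\frac12-\frac\alpha{10}.
\]
Let $n_0$ be an upper bound on the number of points that an induced path can have in $B(0,6R)$. Such a bound exists because a set of diameter $1/2$ contains at most two points of an induced path.

A \emph{$\delta$-frame} consists of points $a,b$ and lists $S_1,S_2$, each of at most $n_0$ points of norm at most $6R$, with $b\in S_2$. It must be of one of two types.
\begin{itemize}
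\item[(I)] We have $a\in S_1$ and $R-2\le|a|\le R$, and $|x|\ge|a|$ for all $x\in S_1$. Moreover $|a|+q-1-\delta\le|b|\le|a|+q$, the other points of $S_2$ have norm at least $|a|+q$, and $\dist(S_1,S_2)\ge1-\delta$.
\item[(II)] We have $S_1=\emptyset$, $\rho\le|a|\le R+3$ and $4R-2\le|b|\le4R$. Moreover $|y|\ge|b|$ for all $y\in S_2$, and $\langle a,b\rangle\le|a||b|/2$.
\end{itemize}
A \emph{$\delta$-wiring} of a frame consists of sequences $W_1,W_2$ of at most $1/\delta$ points each, ending at $(r+\frac15)e_1$ and $-(r+\frac15)e_1$ respectively, with the following properties.
\begin{itemize}
\item[(W1)] Consecutive points of $(a,W_1)$, and of $(b,W_2)$, are at distance at most $1-\delta$. In type (II), the first point of $W_1$ is within $\frac15-\delta$ of $a$.
\item[(W2)] The distances $\dist(W_1,S_2\cup W_2)$ and $\dist(W_2,S_1)$ are at least $1+\delta$. The distances $\dist(W_1,-re_1)$ and $\dist(W_2,re_1)$ are at least $2$.
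\item[(W3)] The $\delta$-neighbourhood of $W_1$ avoids $B(0,r)$ and lies in the convex hull of $a$ and $B(0,\rho)$. The same holds for $W_2$ and $b$.
\end{itemize}

\begin{lemma}\label{lem:wire}
There exists $\delta\in(0,1/10)$ such that every $\delta$-frame has a $\delta$-wiring.
\end{lemma}

\begin{proof}
It suffices to give each $0$-frame a $\delta$-wiring for some $\delta>0$. Indeed, counterexamples with $\delta\to0$ would have a subsequence converging to a $0$-frame, and a wiring of the limit would serve for all nearby frames.

We first describe how the wires end. Suppose that they arrive radially at the sphere of radius $\rho/20$, in directions making an angle of at least $\pi/3$. By opening the angle to $\pi$ and then rotating, we find $10$-Lipschitz paths of unit vectors $v_1(t),v_2(t)$, $t\in[0,1]$, which lead from these directions to $e_1,-e_1$ and always make an angle of at least $\pi/3$. Follow the curves $\frac\rho{20}(1-\frac t2)v_i(t)$, and then the axis. The resulting curves are at distance at least $c\rho$ from one another, with $c$ absolute, and we place points along them with spacing $1/2$ or less.

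In type (II) we simply go radially from $a$ and from $b$ to this sphere. Now consider type (I). Let $n=-b/|b|$, and write $a=b+we+un$, where $w\ge0$ and $e$ is a unit vector orthogonal to $n$. The wire $W_2$ goes radially, through the points $b_j=b+j\sigma n$ with $j\ge1$ and $\sigma=1-\alpha^2$. The wire $W_1$ goes straight from $a$ to $p=\alpha|b|e$, through points $a_1,a_2,\ldots$ with spacing $\sigma\sqrt{1+\alpha^2}<1$, and then continues radially. Since $|p|=\rho/10+O(1)$ and $\langle a,p\rangle\ge0$, the segment $[a,p]$ stays outside $B(0,\rho/12)$. The two wires reach radius $\rho/20$ in orthogonal directions. Properties (W1) and (W3) are clear, and there are three distances to check.

First, all points of $W_1$ have norm at most $|a|-0.8$, so $\dist(W_1,S_2\setminus\{b\})>1$.

Second, let $x\in S_1$ and $y=b+\tau n=\mu b$, where $\tau\ge\sigma$ and $\mu=1-\tau/|b|$. Since $|x|\ge|b|-q$ and $|b-x|\ge1$,
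\[
|y-x|^2=\mu|b-x|^2+(1-\mu)\big(|x|^2-\mu|b|^2\big)\ge1+\tau\big(\tau-2q-1/|b|\big)>1,
\]
because $\sigma-2q=\alpha/5-\alpha^2>0$ and $\rho$ is large. So $\dist(W_2,S_1)>1$.

Third, we show that $|a_i-b_j|>1$ for $i\ge1$ and $j\ge0$, where $b_0=b$. The $e$-coordinate of $b_j$ is zero, and that of $a_i$ moves linearly from $w$ to $|p|$. Suppose that $|a-b|>10$. If $\langle a,b\rangle>0$ then $w\ge6$, and we are done. Otherwise $[a,p]$ lies in the half-space $\langle\cdot,b\rangle\le0$, which is far from every $b_j$.

Suppose finally that $|a-b|\le10$. Then $u=|b|-|a|+O(1/\rho)$, so $|u|\le\frac12+\frac\alpha{10}+O(1/\rho)$. Since $w^2+u^2\ge1$, we have $w\ge0.85$. For $i\ge1/\alpha$ the $e$-coordinate of $a_i$ exceeds $1$. For $1\le i\le1/\alpha$ we have $a_i=a+i\sigma(n+\alpha e)+O(1/\rho)$. Moreover, for every integer $k$,
\[
(u+k\sigma)^2\ge\min\big\{u^2,(\sigma-|u|)^2\big\}\ge u^2-\alpha/2 .
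\]
Hence $(w+i\sigma\alpha)^2+(u+(i-j)\sigma)^2\ge w^2+\frac32\alpha+u^2-\frac12\alpha\ge1+\alpha$, and $|a_i-b_j|>1$ if $\rho$ is large.
\end{proof}

\section{Proof of the comparison theorem}\label{sec:comp}

Fix $\delta$ as in Lemma~\ref{lem:wire}, a $\delta$-close norm, a switch of strength $\kappa>0$, and a set $Z$. Let $E_z$ be the operator which averages over $X_z$. For $z\in Z$, let $P_z$ be the conditional expectation given $\SS_{\{z\}}$, and for $z\notin Z$ let $P_z=I$. These are commuting orthogonal projections, and $E_z\le P_z\le I$.

\subsection{A local inequality}

If $o$ is the centre of a cell, let $U(o)$ be the union of the cells which meet $B(o,5R)$. Let $D$ be a convex set, let $A_1,A_2\subset D$, and set $D^\circ=D\setminus(A_1\cup A_2)$. We call $(D,A_1,A_2)$ \emph{regular at $o$} if $D^\circ\cap B(o,5R)$ is convex and contains $B(o,\rho)$, and one of the following holds, possibly after exchanging $A_1$ and $A_2$.
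\begin{itemize}
\item[(I)] Neither $A_1$ nor $A_2$ meets $B(o,R+2)$.
\item[(II)] $A_2$ does not meet $U(o)$, and $A_1$ contains a ball $B(a,1/4)$ such that $|a-o|\le R+3$ and $\langle y-o,a-o\rangle\le|a-o|^2$ for all $y\in D^\circ\cap B(o,5R)$.
\end{itemize}
Let $\omega$ denote a locally finite set outside $U(o)$, together with a regular triple. For $\zeta\subset U(o)$, let $f_\omega(\zeta)$ indicate that the graph on $(\omega\cup\zeta)\cap D$ joins $A_1$ to $A_2$. A \emph{connection function at $o$} is a function of $\zeta=\eta\cap U(o)$ of the form $\varphi(\zeta)=\int f_\omega(\zeta)\,\mu(d\omega)$, where $\mu$ is a probability measure.

\begin{lemma}\label{lem:local}
Let $o$ be the centre of $Q_w$, where $w\in Z$, and suppose that $Q_z\subset B(o,R-3)$. Then every connection function $\varphi$ at $o$ satisfies
\[
\|(I-E_z)\varphi\|_2^2\le\frac C\kappa\,\|(I-P_w)\varphi\|_2^2 .
\]
\end{lemma}

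\begin{proof}
Take $o=0$, and write $U=U(0)$, $U'=U\setminus B(0,r)$ and $\zeta^-=\zeta\setminus Q_z$. For a configuration $\xi$ in $U'$, let $\Omega(\xi)$ be the set of $\omega$ such that $f_\omega(\xi\cup\gamma)=\beta(\gamma)$ for every wired $\gamma$. Let $\Delta(\xi)=\mu(\Omega(\xi))$. We write $dW$ for the sum of the Lebesgue measures on $(U')^j$ over $j\le2/\delta$.

\medskip\noindent\textbf{Claim.} If $f_\omega(\zeta)=1$ and $f_\omega(\zeta^-)=0$, then there is a set $S\subset\zeta\cap U'$ with $|S|\le2n_0$ such that $\int\mathbf 1\{\omega\in\Omega(S\cup W)\}\,dW\ge c$.

\medskip
Take a shortest path from $A_1$ to $A_2$ in $(\omega\cup\zeta)\cap D$. It is induced, and it visits $Q_z$. Let $\pi_1$ be its part before the first visit to $Q_z$. Let $\pi_2$ be its part after the last visit, traversed starting from $A_2$. Let $\CC$ be the set of points connected to $A_1$ in $(\omega\cup\zeta^-)\cap D$. Then $\CC$ contains $\pi_1$, and is disjoint from $\pi_2$ and $A_2$.

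In case (I), let $a$ be the first point of $\pi_1$ with $|a|\le R$, and let $b$ be the first point of $\pi_2$ with $|b|\le|a|+q$. In case (II), take $a$ from the definition of regularity, and let $b$ be the first point of $\pi_2$ with $|b|\le4R$. Let $S_2$ be the set of points of $\pi_2$, up to and including $b$, which lie in $U$. Define $S_1$ in the same way from $\pi_1$ and $a$ in case (I), and let $S_1=\emptyset$ in case (II). This is a $\delta$-frame of the corresponding type. Take a $\delta$-wiring of it, and move each point of $W=W_1\cup W_2$ by less than $\delta/10$. The configurations so obtained have $dW$-measure at least $c$.

Let $S=S_1\cup S_2$, let $\gamma$ be wired, and consider $\omega\cup S\cup W\cup\gamma$. By (W3) and convexity, $W_2\subset D^\circ$ and $W_1\subset D\setminus A_2$. By (W1), $W_1$ joins $t_1$ to $A_1$ and $W_2$ joins $t_2$ to $A_2$, with the help of the retained parts of $\pi_1$ and $\pi_2$. So there is a connection if $\beta(\gamma)=1$.

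If $\beta(\gamma)=0$, consider the union of $\CC\cap\omega$, $S_1$, $W_1$ and the component of $t_1$ in $\gamma$. It contains every point in $A_1$, and no point in $A_2$. No edge within $D$ leaves it: this follows from the definition of $\CC$, from (W2), and from the facts that $W\cup\gamma$ is far from $\omega$ and $\gamma$ is far from $S$. So there is no connection, and the claim is proved.

\medskip
Set $J(S)=\int\Delta(S\cup W)\,dW$. Integrating the claim with respect to $\mu$ gives
\[
0\le\varphi(\zeta)-\varphi(\zeta^-)\le C\sum_{S\subset\zeta\cap U',\ |S|\le2n_0}J(S).
\]
The sum has at most $(|\zeta|+1)^{2n_0}$ terms, and $\varphi(\zeta^-)$ does not depend on $X_z$. By Cauchy--Schwarz and the Mecke formula,
\[
\|(I-E_z)\varphi\|_2^2\le C\sum_{k\le2n_0}\int_{(U')^k}\int\Delta(S\cup W)^2\,dW\,dS\le C\,\E\big[\Delta(\eta\cap U')^2\big].
\]
The last step holds because $S\cup W$ has boundedly many points, and $U'$ has bounded volume.

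On the other hand, on $\Gamma$ we have $\varphi=\varphi_0+\beta\cdot(\varphi_1-\varphi_0)$, where $\varphi_0,\varphi_1$ depend only on $t_1$, $t_2$ and $\eta\cap U'$. By monotonicity, $\varphi_1-\varphi_0\ge\Delta(\eta\cap U')$. Since $\eta\cap U'$ is independent of the switch, $\|(I-P_w)\varphi\|_2^2\ge\kappa\,\E[\Delta(\eta\cap U')^2]$.
\end{proof}

\subsection{Interpolation}

\begin{prop}\label{prop:int}
Let $F$ be a bounded function of $\eta$ which depends on finitely many cells. Suppose that, for all but $n$ of these cells $Q_z$, we are given
\begin{itemize}
\item a point $w(z)\in Z$ whose cell has centre $o$, with $Q_z\subset B(o,R-3)$;
\item a function $F_z$ which, for each fixed configuration outside $U(o)$, is a connection function at $o$.
\end{itemize}
Let $\Lambda=\sum_z\|F-F_z\|_2^2$. Then
\[
\big\|\E[F\,|\,\SS_Z]\big\|_2^2\le e^n\Big(\E\big[F(\eta)F(\eta^{[c\kappa]})\big]+\Lambda\Big).
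\]
\end{prop}

\begin{proof}
Independently for each $z$, let $\Pi_z$ equal $E_z$, $P_z$ or $I$ with probabilities $s$, $t$ and $1-s-t$. Write $\Pi$ for the product of all the $\Pi_z$. Write $\Pi^z$ and $\Pi^U$ for the products which omit $z$, or all the cells of $U$. Set $\Phi(s,t)=\mathbf E\|\Pi F\|_2^2$, where $\mathbf E$ averages over these choices. Then
\[
\Phi(s,0)=\E\big[F(\eta)F(\eta^{[s]})\big],\qquad\Phi(0,1)=\big\|\E[F\,|\,\SS_Z]\big\|_2^2,
\]
\[
-\partial_s\Phi=\sum_z\mathbf E\|(I-E_z)\Pi^zF\|_2^2,\qquad-\partial_t\Phi=\sum_z\mathbf E\|(I-P_z)\Pi^zF\|_2^2 .
\]
Assume that $s+t\le1/2$. Each of the $n$ excluded cells contributes at most $\mathbf E\|\Pi^zF\|_2^2\le2\Phi$ to $-\partial_s\Phi$.

For any other cell, write $w=w(z)$ and $U=U(o)$. Once the variables outside $U$ are fixed, $\Pi^UF_z$ is an average of connection functions, and hence is itself one. By Lemma~\ref{lem:local} and the triangle inequality,
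\[
\|(I-E_z)\Pi^zF\|_2^2\le\|(I-E_z)\Pi^UF\|_2^2\le\frac C\kappa\Big(\|(I-P_w)\Pi^UF\|_2^2+\|F-F_z\|_2^2\Big).
\]
With probability at least $c$, all the operators $\Pi_y$ in $U$ equal $I$. Therefore
\[
\mathbf E\|(I-P_w)\Pi^UF\|_2^2\le C\,\mathbf E\|(I-P_w)\Pi^wF\|_2^2 .
\]
Each $w$ serves boundedly many $z$, so for some constant $C_1\ge1$,
\[
-\partial_s\Phi\le\frac{C_1}\kappa\big(-\partial_t\Phi+\Lambda\big)+2n\Phi .
\]
Let $\eps=\kappa/(2C_1)$ and $\psi(\tau)=\Phi(\tau\eps,(1-\tau)/2)$. Then $\psi'\ge-\Lambda/2-n\psi$ on $[0,1]$. It follows that $\Phi(0,1)\le\psi(0)\le e^n(\psi(1)+\Lambda)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
Let $Q_z$ be a cell which meets $D$. There is a ball of radius $\rho+\ell$ in $D^\circ$ whose centre is within distance $\sqrt d(\rho+\ell)+2$ of $Q_z$. Since $Z$ is $\ell$-dense and $\rho$ is large, there is a cell of $Z$ whose centre $o$ satisfies $B(o,\rho)\subset D^\circ$ and $Q_z\subset B(o,R-3)$.

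The triple $(D,A_1,A_2)$ is regular at $o$. Indeed, if $A_i$ meets $B(o,R+2)$, then we take $a$ on the line through $o$ parallel to $e_1$, halfway through $A_i$. Now apply Proposition~\ref{prop:int} with $F_z=F=f_D$ and $n=\Lambda=0$, and subtract $\E[f_D]^2$ from both sides.
\end{proof}

\section{The algorithm approach}\label{sec:alg}

The following lemma is the revealment theorem of Schramm and Steif~\cite{SS}. We include their proof, since we need to allow cells in place of bits, and a function which depends on the auxiliary randomness.

\begin{lemma}\label{lem:SS}
Let $H\in\{0,1\}$ depend on finitely many cells and on an independent variable $v$, and let $F=\E[H\,|\,\eta]$. Suppose that an algorithm which knows $v$ determines $H$ by querying cells one at a time, and that it queries each cell with probability at most $\delta_0$. Then
\[
\E\big[F(\eta)F(\eta^{[s]})\big]\le\E[F]^2+\delta_0\E[F]/s^2 .
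\]
\end{lemma}

\begin{proof}
Let $F=\sum_SF_S$ be the Hoeffding decomposition over sets of cells, and let $G=\sum_{|S|=k}F_S$, where $k\ge1$. Let $J$ be the set of queried cells, and let $\mathcal F$ be generated by $v$ and the run of the algorithm. Given $\mathcal F$, the degree $k$ part of $G$, as a function of the other cells, is $\sum_{|S|=k,\,S\cap J=\emptyset}F_S$. Its squared norm is at most $\Var(G\,|\,\mathcal F)$. Hence
\[
\|\E[G\,|\,\mathcal F]\|_2^2\le\sum_{|S|=k}\P(S\cap J\ne\emptyset)\|F_S\|_2^2\le k\delta_0\|G\|_2^2 .
\]
Since $\|G\|_2^2=\E[HG]\le\E[F]^{1/2}\|\E[G\,|\,\mathcal F]\|_2$, we obtain $\|G\|_2^2\le k\delta_0\E[F]$. Now multiply by $(1-s)^k$ and sum over $k$.
\end{proof}

\subsection{Crossings of boxes}

\begin{lemma}\label{lem:box}
If $(D_n)$ is admissible, then $\Cov\big(f_{D_n}(\eta),f_{D_n}(\eta^{[s]})\big)\to0$ for every $s>0$.
\end{lemma}

\begin{proof}
Suppose first that $\theta(\lambda)=0$. Choose a hyperplane orthogonal to $e_1$ uniformly in the middle third of the box, and explore the components of all points within distance $1$ of it. This determines $f_D$. For each $j\ge1$, a given cell is queried with probability at most $Cj/(b_1-a_1)+C\theta_j$, where $\theta_j$ is the probability that the component of a point added at the origin reaches distance $j$. Since $\theta_j\to0$, Lemma~\ref{lem:SS} applies.

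If $\theta(\lambda)>0$ then the boxes are cubes, and we show that $\E[f_{D_n}]\to1$. The concentric cube of side $k$ meets an infinite component with probability $1-o_k(1)$. By symmetry and the square-root trick, with probability $1-o_k(1)$ it is joined in $D_n$ to both $A_1$ and $A_2$. The infinite component is unique~\cite{MR}, so for fixed $k$ these two paths are connected in $D_n$, except with probability $o_n(1)$.
\end{proof}

\subsection{The magnetization}

Let $V$ be a small compact neighbourhood of the identity in $\MM$. For $g\in V$, let $\CC_g$ be the component in $G_g$ of a point added at the origin, and let $N_g$ be the number of cells which it meets. For $h\in(0,1)$, set
\[
F_{g,h}=1-(1-h)^{N_g},\qquad M_h=\E[F_{I,h}]\ge h .
\]
If each cell is marked independently with probability $h$, then $F_{g,h}$ is the conditional probability that $\CC_g$ meets a marked cell. Applying $g^{1/2}$, or a translation, changes the number of cells met by a set by at most a bounded factor. So $\E[F_{g,h}]\asymp M_h$, and the same is true if the point is added elsewhere. Let $F^D_{g,h}$ be defined in the same way using only $\eta\cap D$, where $D\ni0$ is a large cube made of cells.

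\begin{lemma}\label{lem:ghost}
$\E\big[F^D_{g,h}(\eta)F^D_{g,h}(\eta^{[s]})\big]\le CM_h^2/s^2$.
\end{lemma}

\begin{proof}
We use the marks as auxiliary randomness, as in~\cite{Hut}. Query the marked cells, and explore the components in $\eta\cap D$ of their points. This determines whether the origin is joined in $D$ to a marked cell. A cell is queried only if it is marked, or lies within distance $2$ of a point whose component meets a marked cell. This has probability at most $h+CM_h\le CM_h$, so Lemma~\ref{lem:SS} applies.
\end{proof}

\subsection{The planar one-arm event}

In the plane we need an exponent strictly smaller than $2$. Let $d=2$ and $\lambda=\lambda_c$. Let $O$ be the union of the ellipses $\{y:|y-x|_g\le1/2\}$ over $x\in\eta$. Let $\pi(a,b)$ be the probability that $O$ crosses the annulus $a\le|x|\le b$, and set $\pi(b)=\pi(2,b)$. Let $f_{g,n}$ indicate that $\CC_g$ contains a point of norm at least $n$.

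We use the following standard consequences of the RSW theorem for the Boolean model~\cite{Alex} and the Harris inequality, which hold uniformly in $g\in V$. Multiplying $a$ or $b$ by a constant changes $\pi(a,b)$ by a bounded factor. Moreover $\pi(b)\asymp\pi(a)\pi(a,b)$ and $\E[f_{g,n}]\asymp\pi(n)$. Finally, for some $c_1\in(0,1/2)$,
\begin{equation}\label{eq:RSW}
c(a/b)^{1/2}\le\pi(a,b)\le C(a/b)^{c_1},
\end{equation}
and the upper bound also holds for vacant crossings. The lower bound is the usual argument of van den Berg and Kesten: a crossing at scale $b$ gives two disjoint arms from one of $Cb/a$ discs of radius $a$, and we apply the inequality of~\cite{vdB}.

\begin{lemma}\label{lem:arm}
There exists $\gamma<2$ such that $\E\big[f_{g,n}(\eta)f_{g,n}(\eta^{[s]})\big]\le C\pi(n)^2s^{-\gamma}$.
\end{lemma}

\begin{proof}
The left-hand side decreases with $s$, so we may assume that $s$ is small. For large $a$ and $b\ge100a$, consider an annulus whose radii are uniform in $[2a,3a]$ and $[b/3,b/2]$. Let $F_{a,b}$ be the conditional probability, given $\eta$, that $O$ crosses it. Then $\E[F_{a,b}]\asymp\pi(a,b)$. We have two algorithms for this event.

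The first explores the occupied components which meet the outer circle. By~\eqref{eq:RSW}, it queries each cell with probability at most $Cb^{-1}\sum_{j\le b}\pi(j)\le C\pi(b)$.

The second queries the cells near a \emph{skeleton}, made of the two circles and a uniformly random radial segment joining them. It then follows each component of $\partial O$ in the annulus which meets the skeleton. The remaining components are loops in a simply connected region, so they do not affect the crossing. A cell at distance $j$ from the skeleton is queried only if both an occupied and a vacant arm of length $j-C$ start near it. By Harris, this has probability at most $C\pi(j)j^{-c_1}$. The distance is at most $j$ with probability at most $Cj/a$. Summing over dyadic $j$ and using~\eqref{eq:RSW}, we find that each cell is queried with probability at most $C\pi(a)a^{-c_1}$.

By Lemma~\ref{lem:SS}, therefore,
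\begin{equation}\label{eq:two}
\frac{\E[F_{a,b}(\eta)F_{a,b}(\eta^{[s]})]}{\pi(a,b)^2}\le C\Big(1+\frac{\pi(a)}{s^2}\min\big\{1,\,a^{-c_1}(b/a)^{1/2}\big\}\Big).
\end{equation}
Choose $b$ with $\pi(b)=s^2$, so that $b\ge cs^{-4}$, and let $a=b^{1-c_1/2}$. If $n\ge100b$, then $f_{g,n}$ is at most the product of $F_{a,b}$, $F_{b,n}$ and the indicator of a crossing from radius $2$ to radius $a$. These three functions depend on disjoint sets of cells. Using~\eqref{eq:two} for the first two, we get
\[
\frac{\E[f_{g,n}(\eta)f_{g,n}(\eta^{[s]})]}{\pi(n)^2}\le C\Big(\frac1{\pi(a)}+\frac{a^{-c_1}(b/a)^{1/2}}{s^2}\Big)\le\frac{C\,b^{-c_1^2/2}}{s^2}\le Cs^{-2+2c_1^2}.
\]
If $100a\le n<100b$ we use $F_{a,n}$ in place of $F_{a,b}F_{b,n}$, and if $n<100a$ we use only the trivial bound $C/\pi(n)$. The same estimate follows.
\end{proof}

\section{Proofs of Theorems~\ref{thm:chaos} and~\ref{thm:all}}\label{sec:main}

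By Theorem~\ref{thm:comp} and Lemma~\ref{lem:box}, it only remains to find suitable switches.

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Suppose that $(a)$ fails for a box $D$. Conditional expectations on different cells commute, so there is a single cell $Q\subset D^\circ$ such that $f_D$ is not determined by the observation of $Q$ and the variables $X_z$ of all other cells. Translate so that $Q$ is centred at the origin, and choose $r$ with $D\subset B(0,r/2)$. Let $\HH$ be generated by the observation of $Q$ and by $\eta\cap B(0,r)\setminus Q$. Then $\E[\Var(f_D\,|\,\HH)]>0$.

Let $\Gamma_\eps\in\HH$ be the event that no point of $\eta\cap(A_1\cup A_2)$ is within distance $\eps$ of $D^\circ$. Fix $\eps>0$ so small that $\E[\mathbf 1_{\Gamma_\eps}\Var(f_D\,|\,\HH)]>0$. Place a fine connected net of points just outside each of the two faces $x_1=a_1$ and $x_1=b_1$. On $\Gamma_\eps$, the points of $\eta\cap D$ adjacent to these nets are exactly those in $A_1$ and those in $A_2$, respectively. Join the nets to $-(r-\frac12)e_1$ and $(r-\frac12)e_1$ by chains along the axis, with steps of length at most $0.8$ and last step equal to $0.8$.

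Let $\Gamma$ be the event that $\Gamma_\eps$ holds, and that $\eta\cap B(0,r)\setminus D$ consists of one point in a tiny ball around each of these positions. On $\Gamma$ the configuration is wired and $\beta=f_D$. So $(\HH,\Gamma)$ is a switch of positive strength.

Now group the cells into cubes of side greater than $2r$, with a translate of $Q$ at the centre of each, and use these cubes as the new cells. We add to $\HH$ the variables $u_z$ of the other old cells in the cube, which does not change the strength. If $Z$ is the set of new cells contained in $D_n^\circ$, then $\YY_{D_n}\subset\SS_Z$. Hence $(b)$ follows from Theorem~\ref{thm:comp} and Lemma~\ref{lem:box}.
\end{proof}

For the remaining results we use a standard configuration, which has a gap in a prescribed direction. Let $r$ be large, and let $v$ be a unit vector. Follow a curve which starts at $v/2$, goes radially outwards, turns slowly towards $e_1$ as its distance from the origin grows, and ends along the axis at $(r-\frac12)e_1$. Place points on it with steps between $0.5$ and $0.8$, the last step being $0.8$. Add the reflection of this chain in the origin. The two chains are at distance at least $1.4$, except for the pair $\pm v/2$. All the points are at distance at least $0.1$ from one another, and their number is bounded in terms of $r$. We call this the \emph{gap configuration} in direction $v$. If its points are moved by at most $1/50$, it remains wired, and $\beta$ is the state of the edge across the gap.

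\begin{proof}[Proof of Theorem~\ref{thm:chaos}]
In part $(ii)$ let $K$ be the preimage of the closed unit ball under $T$, and in part $(i)$ let $T$ be the identity. In both cases the second event is a connection in the $K$-graph from $T^{-1}A_1$ to $T^{-1}A_2$ inside $T^{-1}D_n$, and $K$ is not the unit ball. So there is a unit vector $v\notin\partial K$.

Take $r$ large, with $K\subset B(0,r-1)$, and let $L=2r+1$. Consider the gap configuration in direction $v$. Move the points other than $\pm v/2$ slightly, so that no difference between $-v/2$ and another point lies on $\partial K$. Let $\Gamma$ be the event that $\eta\cap B(0,r)$ consists of one point in a tiny ball around each position, and on $\Gamma$ let $y$ be the point near $-v/2$. Let $\HH$ reveal $\eta\cap B(0,r)$, except that on $\Gamma$ it hides the position of $y$ within its ball.

This is a switch of positive strength for the Gilbert graph, since $|v|=1$. But the neighbours of $y$ in the $K$-graph do not depend on its position within its ball. Let $Z$ be the set of cells which avoid the $2d+2$ hyperplanes bounding $T^{-1}D_n$, $T^{-1}A_1$ and $T^{-1}A_2$. Then $Z$ is $\ell$-dense for some $\ell$ independent of $n$, and the second event is $\SS_Z$-measurable. The covariance is therefore at most $\Var(\E[f_{D_n}\,|\,\SS_Z])^{1/2}$ in absolute value, and this tends to zero by Theorem~\ref{thm:comp} and Lemma~\ref{lem:box}.
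\end{proof}

\section{Exceptional ellipsoids}\label{sec:exc}

Let $\lambda=\lambda_c$. Fix $r$ large enough for the gap configurations, and set $L=2r+1$ and $\ell=3L\sqrt d$. Take $V$ so small that all the norms $|\cdot|_g$ with $g\in V$ are $\min\{\delta,1/100\}$-close. For rare events we need a switch which hides information from two models at once, and does so independently. We write $\|g-g'\|$ for the operator norm.

\begin{lemma}\label{lem:pair}
Let $g,g'\in V$ be distinct. There are a $\sigma$-field $\HH$ and disjoint events $\Gamma,\Gamma'$ such that $(\HH,\Gamma)$ is a switch for $|\cdot|_g$ and $(\HH,\Gamma')$ is a switch for $|\cdot|_{g'}$, both of strength at least $c\|g-g'\|$. Moreover, for every $Z$, the graphs $G_g$ and $G_{g'}$ are conditionally independent given $\SS_Z$, when each hidden point is labelled by its cell.
\end{lemma}

\begin{proof}
Let $t=\|g-g'\|$. By symmetry we may assume that $g-g'$ has a unit eigenvector $v$ with eigenvalue $t$. Then $|w|_g\ge|w|_{g'}+t/5$ whenever $|w-v|\le1/10$.

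Take the gap configuration in direction $v$. Let $\Gamma_0$ be the event that $\eta\cap B(0,r)$ consists of a point $y$ within $1/50$ of $-v/2$, and one point within $1/500$ of each other position. Then $\P(\Gamma_0)\ge c$. Let $x$ be the point near $v/2$. Given $\Gamma_0$ and all the points except $y$, the edge $xy$ is present in both graphs with probability at least $c$, in neither with probability at least $c$, and in $G_{g'}$ alone with probability at least $ct$. No other edge which depends on $y$ changes as $y$ moves, except possibly edges from $y$ into its own chain. To exclude these, we choose the first three steps of each chain to have length $0.7$, and $r$ so large that they are radial.

Divide the ball of $x$ into two halves. Let $\Gamma$ be the event that $\Gamma_0$ holds, $x$ is in the first half and $xy\in G_{g'}$. Let $\Gamma'$ be the event that $\Gamma_0$ holds, $x$ is in the second half and $xy\notin G_g$. Let $\HH$ reveal $\eta\cap B(0,r)$, except that on $\Gamma\cup\Gamma'$ it reveals only which of the two events holds and the points other than $y$. Both strengths are at least $ct$. Given $\SS_Z$, the hidden points are independent. The graph $G_g$ depends only on those in cells where $\Gamma$ holds, and $G_{g'}$ only on those in cells where $\Gamma'$ holds.
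\end{proof}

\begin{prop}\label{prop:second}
For all distinct $g,g'\in V$ and all $h\in(0,1)$,
\[
\E[F_{g,h}F_{g',h}]\le CM_h^2\,\|g-g'\|^{-2}.
\]
If $d=2$ and $n$ is large, then also $\E[f_{g,n}f_{g',n}]\le C\,\E[f_{I,n}]^2\,\|g-g'\|^{-\gamma}$, with $\gamma<2$ as in Lemma~\ref{lem:arm}.
\end{prop}

\begin{proof}
Use the switches of Lemma~\ref{lem:pair}. For the first bound, let $Z$ consist of the cells of a large cube $D$ other than $Q_0$. Write $F=F^D_{g,h}$ and $F'=F^D_{g',h}$. By conditional independence and Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
\E[FF']\le\big\|\E[F\,|\,\SS_Z]\big\|_2\,\big\|\E[F'\,|\,\SS_Z]\big\|_2 .
\end{equation}
We apply Proposition~\ref{prop:int} to $F$. For each cell $Q_z\subset D$ choose $o$ as in the proof of Theorem~\ref{thm:comp}, with $B(o,\rho)\subset D$. Exclude the boundedly many cells for which $0\in U(o)$. For the others, let $F_z$ be the conditional probability, given $\eta$, that the origin is joined in $D$ to a marked cell outside $U(o)$. This is a connection function of type (I), in which the added origin belongs to $\omega$, $A_1=\{0\}$, and $A_2$ is the union of the marked cells in $D\setminus U(o)$.

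Now $F-F_z$ is the conditional probability that the component of the origin meets some marked cells, all of which lie in $U(o)$. Hence $0\le F-F_z\le Ch$ and $\sum_z(F-F_z)\le CF$, and so $\Lambda\le ChM_h\le CM_h^2$. By Proposition~\ref{prop:int} and Lemma~\ref{lem:ghost},
\[
\big\|\E[F\,|\,\SS_Z]\big\|_2^2\le CM_h^2\,\|g-g'\|^{-2}.
\]
The same holds for $F'$. Insert these bounds into~\eqref{eq:CS} and let $D\uparrow\RR^d$.

For the second bound, let $Z$ consist of the cells in $B(0,n)$ other than $Q_0$. Take $D=\RR^2$, $A_1=\{0\}$ and $A_2=\{x:|x|\ge n\}$. For each cell on which $f_{g,n}$ depends, choose $o$ as before, with $B(o,\rho)\subset B(0,n)$. If $0\notin U(o)$ then the triple is regular at $o$; in case (II) we take $a=(n+\frac12)o/|o|$. So Proposition~\ref{prop:int} applies with $\Lambda=0$, and we conclude from~\eqref{eq:CS} and Lemma~\ref{lem:arm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exc}]
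If $d\ge3$, set $\xi_k(g)=F_{g,1/k}/M_{1/k}$ and $\gamma=2$. If $d=2$, set $\xi_k(g)=f_{g,k}/\E[f_{I,k}]$, and take $\gamma<2$ from Lemma~\ref{lem:arm}. In both cases $\gamma<m$, and
\begin{equation}\label{eq:mom}
\E[\xi_k(g)]\asymp1,\qquad\E[\xi_k(g)\xi_k(g')]\le C\|g-g'\|^{-\gamma}.
\end{equation}
Let $\mathcal E_n=\{g\in V:N_g\ge n\}$. This set is closed. Indeed, $N_g\ge n$ is witnessed by one of finitely many subgraphs in $B(0,Cn)$, and the presence of an edge is a closed condition on $g$.

We claim that, for each $n$,
\begin{equation}\label{eq:escape}
\sup_{g\in V}\E\big[\xi_k(g)\mathbf 1\{g\notin\mathcal E_n\}\big]\to0\quad\text{as }k\to\infty .
\end{equation}
For $d=2$ this is immediate. For $d\ge3$ the expectation is at most $nh/M_h$, where $h=1/k$, and $M_h/h\to\E[N_I]$ as $h\to0$. The expected volume of the occupied component of the origin is at least $c/(\lambda_c-\lambda)$ for $\lambda$ slightly below $\lambda_c$~\cite{DM}. Hence $\E[N_I]=\infty$ at $\lambda_c$, which proves~\eqref{eq:escape}.

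Let $\nu_k(dg)=\xi_k(g)\,dg$, where $dg$ is a smooth volume measure on $V$, and let $0<b<m-\gamma$. By~\eqref{eq:mom} and the Paley--Zygmund and Markov inequalities, there is $c'>0$ such that, for all large $k$, with probability at least $c'$,
\[
\nu_k(V)\ge c'\qquad\text{and}\qquad\iint\|g-g'\|^{-b}\,\nu_k(dg)\,\nu_k(dg')\le1/c' .
\]
By~\eqref{eq:escape}, we may choose $k_n\to\infty$ so that $\E[\nu_{k_n}(V\setminus\mathcal E_n)]\le2^{-n}$. With probability at least $c'$, the two bounds above hold for infinitely many $k_n$, and $\nu_{k_n}(V\setminus\mathcal E_n)\to0$. A subsequential weak limit is then a non-zero measure of finite $b$-energy, carried by $\bigcap_n\mathcal E_n\subset\mathcal E$. By Frostman's criterion, $\mathcal E\cap V$ has dimension at least $b$ with positive probability.

The set $\mathcal E$ is unchanged when $\eta$ is translated, so by ergodicity this probability is $1$. Thus $\dim(\mathcal E\cap V)\ge m-\gamma$ almost surely, for arbitrarily small $V$. Finally, $SL_d(\RR)$ acts smoothly and transitively on $\MM$ and preserves the law of $\eta$. So the same bound holds for each set in a countable base of the topology of $\MM$.
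\end{proof}

\section{Open problems}\label{sec:open}

\subsection{The size of the exceptional set}

We do not expect the bound in Theorem~\ref{thm:exc} to be sharp. It is also too weak to produce exceptional parameters along a given curve in $\MM$.

\begin{conj}
If $\theta(\lambda_c+\eps)=\eps^{\beta+o(1)}$, then $\mathcal E$ has dimension $m-\beta$ almost surely. In the plane, the shear flow $(x,y)\mapsto(x+ty,y)$ has exceptional times at criticality.
\end{conj}

Theorem~\ref{thm:comp} shows that every switch is at least as effective as ordinary noise of comparable strength, but it does not locate the threshold for either. In particular, we have not determined the noise sensitivity exponent of the disc model, as asked in~\cite{ABGM}.

\subsection{Interacting particles}

Our interpolation uses the independence of different cells. The most natural deterministic dynamics has no such structure.

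\begin{qu}
Consider a dilute gas of hard spheres in equilibrium, and join particles which lie within the critical distance of one another. Are crossings sensitive to the Newtonian dynamics?
\end{qu}

\end{document}
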